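\documentclass[reqno]{amsart}

\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bp}{\begin{proof}}
\newcommand{\ep}{\end{proof}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tD}{\tilde\Delta}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title{Fourier multipliers on hyperbolic groups and free quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
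Given a hyperbolic group, we show that two classes of symbols define bounded Fourier multipliers on the noncommutative $L^p$-spaces of its von Neumann algebra for all $1<p<\infty$: the H\"older functions on the Gromov compactification, and the functions of the word length satisfying H\"ormander's condition of order greater than $3/2$. The first result is an analogue of the theorem of Mei and Ricard on free Hilbert transforms, and it holds for the duals of $O_N^+$ and $U_N^+$ as well. The second gives a Littlewood--Paley theory for all hyperbolic groups, including those with property (T). The exponent $3/2$ is optimal.
\end{abstract}

\maketitle

\section*{Introduction}

The classical theory of Fourier multipliers grew out of two kinds of examples. The symbols of the Hilbert and Riesz transforms depend only on the direction of the frequency, while those of the Littlewood--Paley decomposition and of the imaginary powers of the Laplacian depend only on its length. Both kinds are bounded on $L^p$ for $1<p<\infty$ by the theorem of Mikhlin and H\"ormander~\cite{Ho}. When the frequencies form a noncommutative discrete group $\Gamma$, the multipliers act on the $L^p$-spaces of the von Neumann algebra $\LL(\Gamma)$. For a hyperbolic group both notions still make sense: the directions are the points of the Gromov boundary, and the length is the word length.

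For free groups much is known about the first kind. Ozawa~\cite{O2} showed that the projection onto the words with a given first letter is bounded on $L^4$, and asked about other exponents in connection with a compactness problem. Mei and Ricard~\cite{MR} answered this using a free version of Cotlar's identity~\cite{C}. Their method was developed by Mei, Ricard and Xu~\cite{MRX} for free products, and by Gonz\'alez-P\'erez, Parcet and Xia~\cite{GPX} for groups acting on tree-like spaces. Lu and Xia~\cite{LX} treated graph products of finite groups, where the identity fails only for short words and a Haagerup inequality takes care of these. For a general hyperbolic group the boundary is connected, and no exact identity is available even for long words.

As for the second kind, the word length on a free group generates a Markov semigroup~\cite{Ha}, and from this Junge, Le Merdy and Xu~\cite{JLX} obtained bounds for holomorphic symbols. The smooth multiplier theorems of Junge, Mei and Parcet~\cite{JMP} rely on cocycles into Hilbert spaces. These tools give nothing for a hyperbolic group with property (T). For such groups the results of Ozawa~\cite{O1} and of Mei and de la Salle~\cite{MS} bound each dyadic piece of a radial multiplier, but not the sum of the pieces. To the best of our knowledge, the $L^p$-boundedness of both kinds of multipliers has remained open for general hyperbolic groups.

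We settle both problems. Theorem~\ref{thm:boundary} shows that every H\"older function on the Gromov compactification is an $L^p$-multiplier for $1<p<\infty$. It applies more generally to groups with rapid decay, and to the duals of the free quantum groups $O_N^+$ and $U_N^+$ with the compactifications of Vaes, Vergnioux and Vander Vennet~\cite{VV,VVV}. Theorem~\ref{thm:radial} is H\"ormander's theorem for the word length on an arbitrary hyperbolic group, with complete bounds and with the optimal smoothness threshold $3/2$.

The idea behind Theorem~\ref{thm:boundary} comes from the computation of quantum Martin boundaries by Malacarne and Neshveyev~\cite[Lemma~4.5]{MN}. They had to show that an exponentially small perturbation of a random walk on a tree is harmless, although its rate of decay may be much slower than the growth of the tree. They write the error exactly, use the decay only along one geodesic, and sum over everything transversal to this geodesic by an $\ell^2$-estimate. We treat Cotlar's identity in the same way. The defect of this identity at a pair $(g,h)$ is exponentially small in the length of the geodesic $[e,gh]$, and the sum over the part that cancels in the product $gh$ is controlled in $\ell^2$. For radial symbols we compare $a^*a$ with the square function of $a$. The error is then exponentially small in the distance between two dyadic scales, and the sum over the position of these scales is controlled by orthogonality. In this second argument we borrow the doubling scheme from the proof of the noncommutative martingale inequalities by Pisier and Xu~\cite{PX1}, and the paraproducts of Bony~\cite{Bo}.

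\bigskip

\section{Preliminaries}\label{s1}

Throughout the paper $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Noncommutative $L^p$-spaces}

Let $M$ be a von Neumann algebra with a faithful normal finite trace $\tau$, and put $\|a\|_p=\tau(|a|^p)^{1/p}$. We freely use H\"older's inequality, duality, and complex interpolation of linear and sesquilinear maps on the spaces $L^p(M)$, see~\cite{PX2}. A map on $L^p(M)$ is \emph{completely bounded} if its amplifications to $L^p(\Mat_d(\C)\otimes M)$ are bounded uniformly in $d$.

For a finite sequence $(a_j)$ in $M$ and $2\le p<\infty$, put
$$
\|(a_j)\|_p=\max\Big\{\Big\|\sum_j a_j^*a_j\Big\|^{1/2}_{p/2},\Big\|\sum_j a_ja_j^*\Big\|^{1/2}_{p/2}\Big\},\qquad [a_j]_p=\Big(\sum_j\|a_j\|_p^p\Big)^{1/p}.
$$
Then $[a_j]_p\le\|(a_j)\|_p$. The noncommutative Khintchine inequality of Lust-Piquard (see~\cite{PX2}) states that, for independent random signs $\eps_j$,
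\begin{equation}\label{eq:Khin}
\|(a_j)\|_p\le\Big(\E\Big\|\sum_j\eps_ja_j\Big\|_p^p\Big)^{1/p}\le C\sqrt p\,\|(a_j)\|_p.
\end{equation}
Together with H\"older's inequality it gives
\begin{equation}\label{eq:one}
\max\{\|(a_jb)\|_p,\|(ba_j)\|_p\}\le C\sqrt p\,\|(a_j)\|_{2p}\|b\|_{2p}.
\end{equation}
The column with entries $a_jb_j$ is the diagonal matrix with entries $a_j$ times the column with entries $b_j$, and the corresponding row has a similar factorization. Hence, again by H\"older's inequality,
\begin{equation}\label{eq:two}
\|(a_jb_j)\|_p\le[a_j]_{2p}\|(b_j)\|_{2p}+\|(a_j)\|_{2p}[b_j]_{2p}.
\end{equation}

\subsection{Hyperbolic groups and rapid decay}

Let $\Gamma$ be a group with a finite symmetric generating set~$S$. Denote by $|g|$ the word length and by
$$
(g|h)=\tfrac12(|g|+|h|-|g^{-1}h|)
$$
the Gromov product. Let $M=\LL(\Gamma)$, with its canonical trace. The finite sums $a=\sum_ga_g\lambda_g$ are called \emph{polynomials}, and $P_n$ denotes the orthogonal projection onto the span of $\{\lambda_g:|g|=n\}$. A \emph{symbol} $m\in\ell^\infty(\Gamma)$ defines the \emph{Fourier multiplier} $T_m\lambda_g=m(g)\lambda_g$.

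We say that $\Gamma$ has \emph{rapid decay of order} $\kappa$ if
\begin{equation}\label{eq:RD}
\|P_na\|_\infty\le C(n+1)^\kappa\|P_na\|_2\ \ \text{for all}\ \ a\ \ \text{and}\ \ n.
\end{equation}
Hyperbolic groups have this property with $\kappa=1$, see~\cite{Ha,J,dlH}.

If $\Gamma$ is hyperbolic, then by~\cite[Theorem~1]{O1} and~\cite{BF1} the multiplier with symbol $z^{|g|}$, $|z|<1$, is completely bounded on $M$, with cb-norm at most $C|1-z|/(1-|z|)$. Put $L(g)=\max\{|g|,1\}$ and write $f(L)$ for the multiplier with symbol $f\circ L$. Taking $z=e^{-(1+iu)/R}$ and changing the symbol at the identity, we get
\begin{equation}\label{eq:Ozawa}
\|e^{-(1+iu)L/R}\|_{cb}\le C(1+|u|)\ \ \text{for all}\ \ R\ge1,\ u\in\R.
\end{equation}

\subsection{Free quantum groups}\label{ss:free}

Let $G$ be $O_N^+$ or $U_N^+$, with $N\ge3$, and let $\Gamma=\hat G$ be its discrete dual. In this case we put $M=L^\infty(G)$ and take the Haar state as $\tau$. Define $q\in(0,1)$ by $q+q^{-1}=N$.

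By~\cite{B1,B2}, the irreducible representations $U_x$ of $G$ are indexed by the words $x$ in one letter $\alpha=\bar\alpha$, respectively in two letters $\alpha,\bar\alpha$. The word $\bar x$ is obtained by reversing $x$ and conjugating its letters. The representation $U_x\otimes U_y$ is the direct sum of the $U_{st}$ over all factorizations $x=sv$, $y=\bar vt$. As in~\cite[Section~2]{MN}, we realize the space $H_x$ of $U_x$ inside the tensor product of the spaces of its letters. Then $H_{sv}\subset H_s\otimes H_v$, and we denote by $\pi_x$ the projection onto $H_x$. Reversing and conjugating the tensor factors defines antiunitaries $\jmath\colon H_x\to H_{\bar x}$. We will use the estimates
\begin{equation}\label{eq:asym}
\|(\pi_{wy}\otimes1)(1\otimes\pi_{yv})-\pi_{wyv}\|\le Cq^{|y|},\qquad c\dim H_s\dim H_t\le\dim H_{st}\le\dim H_s\dim H_t.
\end{equation}
For the first one see \cite[Appendix]{VV}, \cite[Lemma~A.1]{VVV} or \cite[Proposition~2.3]{MN}. The second follows from the formula for $\dim H_x$ in terms of $q$-numbers.

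Put $K_x=\bar H_x\otimes H_x$. Operators on $H_x$ act on $K_x$ through the second factor. For $\xi\in K_x$, let $u_x(\xi)\in M$ be the corresponding matrix coefficient of $U_x$, so that $\|u_x(\xi)\|_2=(\dim H_x)^{-1/2}\|\xi\|$. The finite sums $a=\sum_xa_x$ of such coefficients are the polynomials, and $P_n$ is the projection onto the coefficients with $|x|=n$. A symbol is an element $m=(m_x)_x$ of $\ell^\infty(\Gamma)=\ell^\infty\text{-}\bigoplus_xB(H_x)$, and $T_mu_x(\xi)=u_x(m_x\xi)$.

Pairing $K_v$ with $K_{\bar v}$ by means of $\jmath$ defines a bilinear map
$$
\mu\colon(K_s\otimes K_v)\times(K_{\bar v}\otimes K_t)\to K_s\otimes K_t.
$$
In orthonormal bases this is matrix multiplication, so $\|\mu(\xi,\zeta)\|\le\|\xi\|\,\|\zeta\|$. Let $\gamma=\gamma_{s,v,t}$ be the restriction of $\mu$ to $K_{sv}\times K_{\bar vt}$, followed by the projection onto $K_{st}$. Then
\begin{equation}\label{eq:product}
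u_x(\xi)u_y(\zeta)=\sum_{x=sv,\ y=\bar vt}\theta_{s,v,t}^{-1}\,u_{st}(\gamma_{s,v,t}(\xi,\zeta)),\qquad\theta_{s,v,t}\ge c\dim H_v.
\end{equation}
Here $\theta_{s,v,t}$ is the squared norm of the intertwiner $H_{st}\to H_{sv}\otimes H_{\bar vt}$ that inserts the vector $\sum_i\xi_i\otimes\jmath\xi_i$, where $(\xi_i)$ is an orthonormal basis of $H_v$. The lower bound is \cite[Lemma~2.2]{MN}. The orthogonal case is the last case in the proof of that lemma and goes back to~\cite{VV}.

By \eqref{eq:asym} and \eqref{eq:product}, if $\eta\in K_{st}$ and $\|\eta\|\le\eps\|\xi\|\,\|\zeta\|$, then
\begin{equation}\label{eq:block}
\|\theta_{s,v,t}^{-1}u_{st}(\eta)\|_2\le C\eps\,\|u_{sv}(\xi)\|_2\|u_{\bar vt}(\zeta)\|_2.
\end{equation}
Such blocks are summed as follows. Suppose that $c_{s,v,t}$ are coefficients of $U_{st}$ with $\|c_{s,v,t}\|_2\le\eps\|a_{sv}\|_2\|b_{\bar vt}\|_2$, and consider the triples for which $|s|$ and one of $|v|,|t|$ have prescribed values. Different pairs $(s,t)$ then give different words $st$. By orthogonality and the Cauchy--Schwarz inequality in $v$,
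\begin{equation}\label{eq:tripod}
\Big\|\sum_{s,v,t} c_{s,v,t}\Big\|_2^2\le\eps^2\sum_{s,t}\Big(\sum_v\|a_{sv}\|_2\|b_{\bar vt}\|_2\Big)^2\le\eps^2\|a\|^2_2\|b\|^2_2.
\end{equation}
Applied to the product $(P_na)b$, this recovers the result of Vergnioux~\cite{V} that \eqref{eq:RD} holds with $\kappa=1$.

\section{Symbols that are continuous on the boundary}\label{s2}

Let $\Gamma$ be a group with rapid decay of order $\kappa$. We define the \emph{modulus of continuity} of a symbol $m$ by
$$
\omega_m(r)=\sup\{|m(g)-m(h)|:(g|h)\ge r\},\qquad r\ge0.
$$
For the dual of $O_N^+$ or $U_N^+$ we take $\kappa=1$ and put
$$
\omega_m(r)=\sup_{|s|\ge r}\,\sup_v\,\max\big\{\|(m_{sv}-m_s\otimes1)\pi_{sv}\|,\|\pi_{sv}(m_{sv}-m_s\otimes1)\|\big\},
$$
where $m_{sv}$ is extended by zero to $H_s\otimes H_v$. In both cases $\omega_m$ is nonincreasing and $\omega_{m^*}=\omega_m$. We call $m$ \emph{regular} if
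$$
\sum^\infty_{n=0}(n+1)^{2\kappa}\omega_m(n)<\infty,
$$
and \emph{H\"older} if $\omega_m$ decays exponentially, at any rate. The next three lemmas provide such symbols.

\begin{lemma}\label{lem:derivative}
Let $m$ be a function on a group $\Gamma$ with rapid decay of order $\kappa$. If $|m(gs)-m(g)|\le C(1+|g|)^{-\beta}$ for some $\beta>2\kappa+2$ and all $g\in\Gamma$, $s\in S$, then $m$ is a regular symbol.
\end{lemma}

\bp
We argue as in~\cite{K}. Every vertex $k$ on a geodesic from $g$ to $h$ satisfies $|k|\ge(g|h)$, and at most $2R+1$ of these vertices satisfy $|k|\le R$. Summing the increments of $m$ along the geodesic, grouped according to the dyadic size of $|k|$, we get $\omega_m(r)\le C(1+r)^{1-\beta}$.
\ep

The lemma applies to the Lipschitz functions for any Floyd metric with exponential scaling. A group that is hyperbolic relative to subgroups with rapid decay has rapid decay~\cite{DS}, and for a suitable exponential scaling its Floyd boundary maps onto its Bowditch boundary~\cite{G}. Such groups therefore have many regular symbols.

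\begin{lemma}\label{lem:Holder}
Let $\Gamma$ be an infinite hyperbolic group. Every function on $\partial\Gamma$ that is H\"older continuous for a visual metric is the boundary value of a H\"older symbol. The H\"older symbols are dense in $C(\Gamma\cup\partial\Gamma)$.
\end{lemma}

\bp
We use the standard properties of the Gromov product on $\Gamma\cup\partial\Gamma$, see~\cite[Chapter~III.H]{BH}. Every $g\in\Gamma$ lies on a bi-infinite geodesic, and one of the ends $\xi_g$ of this geodesic satisfies $(g|\xi_g)\ge|g|-C$. By hyperbolicity, $(\xi_g|\xi_h)\ge(g|h)-C$. So for a H\"older continuous function $f$ on $\partial\Gamma$, the symbol $m(g)=f(\xi_g)$ is H\"older and has boundary value $f$. Such symbols and the finitely supported ones span a dense subspace of $C(\Gamma\cup\partial\Gamma)$.
\ep

For the dual of $O_N^+$ or $U_N^+$, the role of $C(\Gamma\cup\partial\Gamma)$ is played by the C$^*$-algebra $\BB$ of~\cite{VV,VVV}. It consists of all $b\in\ell^\infty(\Gamma)$ such that $\|b_{sv}-\pi_{sv}(b_s\otimes1)\pi_{sv}\|\to0$ as $|s|\to\infty$, uniformly in $v$.

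\begin{lemma}\label{lem:dense}
The H\"older symbols form a dense subspace of $\BB$.
\end{lemma}

\bp
They clearly belong to $\BB$. Given $b\in\BB$ and $n\ge1$, put $m_x=b_x$ for $|x|<n$, and $m_{wy}=\pi_{wy}(b_w\otimes1)\pi_{wy}$ for $|w|=n$. Then $\|m-b\|\to0$ as $n\to\infty$. Let $s=wy$ with $|w|=n$. Since the range of $(b_w\otimes1)\pi_{sv}$ lies in $H_w\otimes H_{yv}$, we have
$$
(m_{sv}-m_s\otimes1)\pi_{sv}=\big(\pi_{wyv}-(\pi_{wy}\otimes1)(1\otimes\pi_{yv})\big)(b_w\otimes1)\pi_{sv}.
$$
By \eqref{eq:asym}, the norm of this operator is at most $Cq^{|s|-n}\|b\|$. The same holds for $b^*$, so $m$ is H\"older.
\ep

\section{Boundedness of the multipliers}\label{s3}

Fix a real function $\phi\in C_c^\infty(\R)$, supported in $[1/2,2]$, such that $\sum_{j\in\Z}\phi(2^{-j}t)^2=1$ for $t>0$. Denote by $H^\sigma$ the $L^2$-Sobolev space on $\R$. We can now state our two theorems.

\begin{theorem}\label{thm:boundary}
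Let $\Gamma$ be a finitely generated group with rapid decay, for example a hyperbolic group, or the dual of $O_N^+$ or $U_N^+$ with $N\ge3$. Then for every regular symbol $m$, in particular for every H\"older symbol, the multiplier $T_m$ is bounded on $L^p(M)$ for all $1<p<\infty$.
\end{theorem}

\begin{theorem}\label{thm:radial}
Let $\Gamma$ be a hyperbolic group with any finite symmetric generating set, and let $\sigma>3/2$ and $1<p<\infty$. Then for every continuous function $m\colon(0,\infty)\to\C$ we have
$$
\|m(L)\colon L^p(\LL(\Gamma))\to L^p(\LL(\Gamma))\|_{cb}\le C\sup_{R>0}\|\phi\,m(R\,\cdot)\|_{H^\sigma},
$$
where $C$ does not depend on $m$.
\end{theorem}

In this section we reduce each theorem to an estimate of an error term. These two estimates are proved in Section~\ref{s4}.

\smallskip

We begin with Theorem~\ref{thm:boundary}. Put $T=T_m$ and $T'a=T(a^*)^*$. For polynomials $a$ and $b$, define
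$$
E(a,b)=(Ta)(T'b)-T(a\,T'b)-T'((Ta)b)+TT'(ab).
$$
The free Cotlar identity of~\cite{MR} says that $E(a,b)$ is a scalar when $\Gamma$ is free and $m(g)$ depends only on the first letter of $g$. The following substitute is enough.

\begin{proposition}\label{prop:Cotlar}
If $m$ is regular, then there is a constant $K$ such that $\|E(a,b)\|_\infty\le K\|a\|_2\|b\|_2$ for all polynomials $a$ and $b$.
\end{proposition}

\bp[Proof of Theorem~\ref{thm:boundary}]
The operator $T$ is bounded on $L^2$. Assume that it is bounded on $L^p$ for some $p\ge2$, with norm $\nu$. Then $T'$ has the same norm. Take a polynomial $a$ with $\|a\|_{2p}=1$ and put $b=a^*$, so that $T'b=(Ta)^*$. By the definition of $E$ and H\"older's inequality,
$$
\|Ta\|_{2p}^2=\|(Ta)(Ta)^*\|_p\le2\nu\|Ta\|_{2p}+\nu^2+K.
$$
Hence $\|Ta\|_{2p}\le(1+\sqrt2)\nu+\sqrt K$. By induction and interpolation, $T$ is bounded on $L^p$ for all $2\le p<\infty$. The adjoint of $T_m$ is $T_{m^*}$, and $m^*$ is regular, so the case $1<p<2$ follows by duality.
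\ep

We turn to Theorem~\ref{thm:radial}. Until the end of its proof we work in $\Mat_d(\C)\otimes\LL(\Gamma)$, and no constant depends on $d$. The \emph{spectrum} of a polynomial $a$ will mean the set $\{L(g):a_g\ne0\}$. It is the same for $a$ and $a^*$. Since $|L(gh)-L(g)|\le L(h)$, multiplication on either side by a polynomial with spectrum in $[1,R]$ moves the spectrum by at most $R$. Put
$$
\Delta_j=\phi(2^{-j}L)^2,\qquad S_k=\sum_{j\le k}\Delta_j,\qquad\tD_j=\sum_{|i|\le2}\Delta_{j+i}.
$$
Then $\Delta_j=0$ for $j<0$ and $\sum_j\Delta_j$ is the identity on polynomials. The symbol of $\tD_j$ equals $1$ where $2^{j-2}\le L\le2^{j+2}$, and vanishes unless $2^{j-3}<L<2^{j+3}$.

Let $\A$ be the space of functions $f(t)=\int_\R e^{iut}\,d\rho(u)$ with $\|f\|_\A=\int(1+|u|)\,d|\rho|(u)<\infty$. This is a unital Banach algebra on which complex conjugation is isometric. By the Cauchy--Schwarz inequality, $H^\sigma$ embeds continuously into $\A$ for $\sigma>3/2$. For a sequence $f=(f_j)_{j\ge0}$ in $\A$, put
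$$
\|f\|=\sup_j\|f_j\|_\A,\qquad A_j=A_j^f=(\phi f_j)(2^{-j}L),\qquad T^f=\sum_{j\ge0}A^f_j,
$$
and let $A_j=0$ for $j<0$. We write $\bar A_j$ for $A_j^{\bar f}$. Note that $A_j=\Delta_j$ if $f_j=\phi$, and that $T^f=m(L)$ if $f_j=\phi\,m(2^j\,\cdot)$.

Call an exponent $p$ \emph{good} if $\|T^fa\|_p\le C\|f\|\,\|a\|_p$ for all $f$ and all polynomials $a$. We have to show that every $p\in(1,\infty)$ is good. The exponent $2$ is good, and the set of good exponents is stable under interpolation and duality.

\begin{lemma}\label{lem:single}
For $2\le p\le\infty$ we have $\|S_ka\|_p\le C\|a\|_p$ and $[A^f_ja]_p\le C\|f\|\,\|a\|_p$, where $[\,\cdot\,]_\infty$ is the supremum of the norms.
\end{lemma}

\bp
Let $\chi\in C_c^\infty(\R)$ and $f_0\in\A$. Then $e^t\chi(t)f_0(t)=\int e^{iut}d\rho(u)$ lies in $\A$, and
$$
(\chi f_0)(L/R)=\int e^{-(1-iu)L/R}\,d\rho(u).
$$
By \eqref{eq:Ozawa}, for $R\ge1$ this operator has cb-norm at most $C_\chi\|f_0\|_\A$. For $k\ge0$ we have $S_k=\chi(2^{-k}L)$ with a fixed $\chi$, so both inequalities hold for $p=\infty$. They are clear for $p=2$, and the general case follows by interpolation.
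\ep

Fix a good exponent $p_0\ge2$. In what follows $2\le p\le p_0$, and the constants may depend on $p_0$ but not on~$p$. For any finite sequence $(c_k)$ we have $\sum_k\Delta_kc_k=\E\,(\sum_k\eps_k\Delta_k)(\sum_l\eps_lc_l)$. Since $p$ is good, \eqref{eq:Khin} gives
\begin{equation}\label{eq:sum}
\Big\|\sum_k\Delta_kc_k\Big\|_p\le C\|(c_k)\|_p.
\end{equation}
The same is then true with $\tD_k$ in place of $\Delta_k$.

\begin{lemma}\label{lem:synthesis}
If $(c_j)$ is a finite sequence of polynomials such that $c_j$ has spectrum in $[2^{j-1},2^{j+1}]$, then $\|\sum_jc_j\|_{2p}\le C\|(c_j)\|_{2p}$.
\end{lemma}

\bp
We may assume that the indices of the nonzero $c_j$ are congruent modulo $6$. Put $b=\sum_jc_j$ and $b_j=\sum_{i<j}c_i$. The spectrum of $c_j^*b_j$ lies in $[2^{j-2},2^{j+2}]$, while for $i>j$ that of $c_j^*c_i$ lies above $2^{j+3}$. Hence $c_j^*b_j=\tD_j(c_j^*b-c_j^*c_j)$, and
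$$
b^*b=\sum_jc_j^*c_j+2\operatorname{Re}\sum_j\tD_j(c_j^*b-c_j^*c_j).
$$
By \eqref{eq:sum}, \eqref{eq:one} and \eqref{eq:two} we get $\|b\|_{2p}^2\le C\|(c_j)\|_{2p}^2+C\|(c_j)\|_{2p}\|b\|_{2p}$, and the lemma follows.
\ep

It remains to bound $\|(A_ja)\|_{2p}$. Call $f$ \emph{unimodular} if $|f_j|=1$ for all $j$ and $\|f\|\le3$. If $h\in\A$ is real and $\|h\|_\A\le1/2$, then $h$ is the average of the two functions $h\pm i\sqrt{1-h^2}$. They have modulus one, and the power series of the square root shows that their norms are at most $3$. So every $f$ with $\|f\|\le1$ is a linear combination of four unimodular sequences with bounded coefficients.

Let $f$ be unimodular, so that $\bar A_jA_j=\Delta_j$. Put
$$
B_j(a,b)=(A_ja)^*A_jb-a^*\Delta_jb,\qquad Z_l(a,b)=\sum_k\Delta_kB_{k+l}(a,b),\qquad\Pi(a,b)=\sum_k\Delta_k(a^*S_{k-4}b).
$$
The spectrum of $(A_ja)^*A_jb$ lies in $[1,2^{j+2}]$, so $\Delta_kB_j(a,b)=-\Delta_k(a^*\Delta_jb)$ for $j\le k-4$. Summing $\Delta_kB_j(a,b)$ over all $j$ and $k$, we obtain the identity
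\begin{equation}\label{eq:identity}
\sum_j(A_ja)^*A_jb=a^*b-\Pi(a,b)+\sum_{l\ge-3}Z_l(a,b).
\end{equation}
All sums here are finite. The terms $Z_l$ are exponentially small in $L^2$.

\begin{proposition}\label{prop:decay}
For all unimodular $f$ and all $l\ge3$ we have $\|Z_l(a,b)\|_2\le C2^{-l/2}\|a\|_4\|b\|_4$.
\end{proposition}

For other exponents we only have a bound without decay, and it involves the quantity that we want to estimate. To make sure that this quantity is finite, fix $J\ge0$ and put
$$
\nu_r=1+\sup\{\|T^fS_J\colon L^r\to L^r\|:\|f\|\le1,\ d\ge1\},\qquad 2\le r<\infty.
$$
By Lemma~\ref{lem:single} we have $\nu_r\le C(J+2)$ for all $r$. The constants below do not depend on $J$.

\begin{lemma}\label{lem:rough}
Let $f$ be unimodular, and let $a=S_Ja_0$ and $b=S_Jb_0$ with $\|a_0\|_{2p},\|b_0\|_{2p}\le1$. Then $\|\Pi(a,b)\|_p\le C\nu_{2p}$ and $\|Z_l(a,b)\|_p\le C\nu_{2p}$ for all $l$.
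\end{lemma}

\bp
By Lemma~\ref{lem:single} and the first inequality in \eqref{eq:Khin},
$$
\|a\|_{2p}\le C,\qquad[A_ja]_{2p}\le C,\qquad\|(A_ja)\|_{2p}\le C\nu_{2p}.
$$
The same holds for $b$, and with $\Delta_j$ or $\tD_j$ in place of $A_j$. The bound for $Z_l$ now follows from \eqref{eq:sum}, using \eqref{eq:two} for the first term of $B_j$ and \eqref{eq:one} for the second.

The spectrum of $S_{k-4}b$ lies in $[1,2^{k-3}]$, so we may replace $a$ by $\tD_ka$ in $\Delta_k(a^*S_{k-4}b)$. Furthermore, $\Delta_k((\tD_ka)^*\Delta_{k+i}b)=0$ for $i\ge5$. Therefore
$$
\Pi(a,b)=\sum_k\Delta_k((\tD_ka)^*b)-\sum^4_{i=-3}\sum_k\Delta_k((\tD_ka)^*\Delta_{k+i}b).
$$
We again apply \eqref{eq:sum}, followed by \eqref{eq:one} for the first sum and \eqref{eq:two} for the others.
\ep

\bp[Proof of Theorem~\ref{thm:radial}]
Let $f$ be unimodular, $2\le r\le p_0$, and $a=S_Ja_0$ with $\|a_0\|_{2r}\le1$. Suppose that $D\ge1$ is a bound for $\sum_{l\ge3}\|Z_l(a,a)\|_r$ valid for all such $f$ and $a_0$. By \eqref{eq:identity} and Lemma~\ref{lem:rough},
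$$
\Big\|\sum_j(A_ja)^*A_ja\Big\|_r\le C\nu_{2r}+D.
$$
Replacing $a$ and $f$ by $a^*$ and $\bar f$, we get the same bound for $\sum_jA_ja(A_ja)^*$. By Lemma~\ref{lem:synthesis} it follows that $\|T^fa\|^2_{2r}\le C(\nu_{2r}+D)$. Taking linear combinations of unimodular sequences we get $\nu_{2r}^2\le C(\nu_{2r}+D)$, and hence
\begin{equation}\label{eq:nu}
\nu_{2r}^2\le CD.
\end{equation}

First take $r=p_0=2$. By Proposition~\ref{prop:decay} and Lemma~\ref{lem:single} we can take $D=C$. So $\nu_4$ is bounded independently of $J$. Since $S_Ja_0=a_0$ for every polynomial $a_0$ and all large $J$, the exponent $4$ is good.

Now let $p_0\ge4$ be good, and let $2\le r<p\le p_0$. Write $1/r=\vartheta/2+(1-\vartheta)/p$, so that $\vartheta\ge2(p-r)/p_0^2$. We interpolate the sesquilinear map $(a_0,b_0)\mapsto Z_l(S_Ja_0,S_Jb_0)$ between Proposition~\ref{prop:decay} and Lemma~\ref{lem:rough}. For $l\ge3$, its norm as a map $L^{2r}\times L^{2r}\to L^r$ is at most $C2^{-\vartheta l/2}\nu_{2p}$. Summing over $l$ and using \eqref{eq:nu}, we get
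$$
\nu_{2r}^2\le\frac{C}{p-r}\,\nu_{2p}.
$$
The number $Q=\sup_{2\le r<p_0}(p_0-r)\nu_{2r}$ is finite. Taking $p=(r+p_0)/2$, we find
$$
(p_0-r)^2\nu_{2r}^2\le4C(p_0-p)\nu_{2p}\le4CQ.
$$
Hence $Q\le4C$, independently of $J$, and every exponent in $[4,2p_0)$ is good. Iterating this step, and then using interpolation and duality, we conclude that every $p\in(1,\infty)$ is good.
\ep

Theorem~\ref{thm:radial} applies in particular under Mikhlin's condition $\sup_tt^k|m^{(k)}(t)|<\infty$, $k=0,1,2$. It also gives the Littlewood--Paley inequalities.

\begin{corollary}
Let $\Gamma$ be a hyperbolic group and $1<p<\infty$. Then the imaginary powers $L^{iu}$ are completely bounded on $L^p(\LL(\Gamma))$, and for every $a\in L^p(\LL(\Gamma))$ the series $\sum_j\Delta_ja$ converges unconditionally to $a$. If $p\ge2$, then $c\|a\|_p\le\|(\Delta_ja)\|_p\le C\|a\|_p$ for all polynomials $a$.
\end{corollary}

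\bp
The function $t^{iu}$ satisfies Mikhlin's condition, and the functions $\sum_j\eps_j\phi(2^{-j}t)^2$ with $|\eps_j|\le1$ do so uniformly. This gives the first two statements and, by \eqref{eq:Khin}, the upper bound. The lower bound follows from \eqref{eq:sum}, since $a=\sum_j\tD_j\Delta_ja$.
\ep

Next, the compactness problem of Ozawa~\cite{O2}, solved for free groups in~\cite{MR}, has a positive answer for all hyperbolic groups. The deduction from $L^p$-boundedness is the one used in those papers.

\begin{corollary}
Let $m$ be a regular symbol on a group $\Gamma$ with rapid decay, and let $b\in\LL(\Gamma)$. Then the map $a\mapsto T_m(ab)-(T_ma)b$ from $\LL(\Gamma)$ to $L^p(\LL(\Gamma))$ is compact for every $2\le p<\infty$.
\end{corollary}

\bp
By Theorem~\ref{thm:boundary}, the norm of this map is at most $C\|b\|_{2p}$, so it suffices to consider $b=\lambda_g$. As $(h|hg)\ge|h|-|g|$, the function $h\mapsto m(hg)-m(h)$ vanishes at infinity. Thus the map is compact into $L^2$. It is also bounded into $L^{2p}$, hence compact into $L^p$ by H\"older's inequality.
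\ep

\begin{remark}
The number $3/2$ in Theorem~\ref{thm:radial} cannot be lowered. We use a computation as in~\cite{BF2}. For $\Gamma=\F_2$ and $n\ge1$, put $\chi_n=\sum_{|g|=n}\lambda_g$. The radial subalgebra is isomorphic to $L^\infty[0,\pi]$, with a measure comparable to $\sin^2t\,dt$, in such a way that
$$
\chi_n=3^{n/2}\,\frac{\sin(n+1)t-\frac13\sin(n-1)t}{\sin t}.
$$
Hence $\|\chi_n\|_1\ge c\|\chi_n\|_2$. Restricting to $t\le1/(n+1)$, we also get $\|\chi_n\|_p\ge cn^{1-3/p}\|\chi_n\|_2$. On the radial subalgebra $P_n$ is the projection onto $\C\chi_n$, so its norm on $L^p$ is at least $cn^{1-3/p}$. On the other hand, for $n\ge2$ we have $P_n=m(L)$, where $m(t)=\psi(t-n)$ with $\psi\in C_c^\infty(-1,1)$ and $\psi(0)=1$. For this $m$ the supremum in the theorem is $O(n^{\sigma-1/2})$. So the inequality of the theorem forces $\sigma\ge3/2-3/p$.
\end{remark}

\begin{remark}
The multipliers in Theorem~\ref{thm:boundary} need not be completely bounded. Let $W_n\subset\F_2$ be the set of the $2^n$ positive words of length $n$, and let $0<\delta<1$. Define $m$ so that $(\delta^{-n}m(gh))_{g,h\in W_n}$ is a Hadamard matrix for each $n$, and $m=0$ outside $\bigcup_nW_{2n}$. This symbol is H\"older. The map $(x_{gh})\mapsto(x_{gh}\lambda_{gh})$ on matrices indexed by $W_n$ is isometric for the $p$-norms. Applying it to the Hadamard matrix, we see that $\|T_m\|_{cb}\ge\delta^n2^{n(1/2-1/p)}$ on $L^p$. For $p>2$ and $\delta$ close to $1$, this is unbounded in $n$.
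\end{remark}

\section{Estimates of the error terms}\label{s4}

It remains to prove Propositions~\ref{prop:Cotlar} and~\ref{prop:decay}. For the first one we will show that
\begin{equation}\label{eq:key}
\|P_nE(a,b)\|_2\le C(n+1)^\kappa\|m\|\,\omega_m(\lfloor n/2\rfloor)\,\|a\|_2\|b\|_2.
\end{equation}
The point is that the number of words of length $n$, or the dimension of the corresponding representations, does not enter this bound. By \eqref{eq:RD} it implies
$$
\|E(a,b)\|_\infty\le C\|m\|\sum^\infty_{n=0}(n+1)^{2\kappa}\omega_m(\lfloor n/2\rfloor)\,\|a\|_2\|b\|_2,
$$
and the series converges for every regular $m$.

\bp[Proof of Proposition~\ref{prop:Cotlar} for groups]
The symbol of $T'$ is $m'(g)=\overline{m(g^{-1})}$, and
$$
E(a,b)=\sum_{g,h}\big(m(g)-m(gh)\big)\big(m'(h)-m'(gh)\big)a_gb_h\lambda_{gh}.
$$
The two differences are bounded by $\omega_m((g|gh))$ and $\omega_m((h^{-1}|h^{-1}g^{-1}))$, respectively. These Gromov products are the lengths of the two parts into which the center of the triangle $e,g,gh$ divides the side $[e,gh]$. Indeed, by definition,
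$$
(g|gh)+(h^{-1}|h^{-1}g^{-1})=|gh|.
$$
So one of them is at least $|gh|/2$. Put $a^+=\sum_g|a_g|\lambda_g$ and $b^+=\sum_h|b_h|\lambda_h$. It follows that
$$
\|P_nE(a,b)\|_2\le2\|m\|\,\omega_m(n/2)\,\|P_n(a^+b^+)\|_2.
$$
The sum over the third leg of the triangle is now estimated in $\ell^2$. For $w=P_nw$ we have, by \eqref{eq:RD},
$$
|\tau(w^*a^+b^+)|\le\|w\|_\infty\|a\|_2\|b\|_2\le C(n+1)^\kappa\|w\|_2\|a\|_2\|b\|_2.
$$
Thus $\|P_n(a^+b^+)\|_2\le C(n+1)^\kappa\|a\|_2\|b\|_2$, which gives \eqref{eq:key}.
\ep

\bp[Proof of Proposition~\ref{prop:Cotlar} for free quantum groups]
The symbol of $T'$ is given by $m'_{\bar x}=\jmath\,m_x\jmath^{-1}$. Since $\jmath$ reverses the tensor factors, we have
$$
\|(m'_{vt}-1\otimes m'_t)\pi_{vt}\|\le\omega_m(|t|),\qquad\|\pi_{vt}(m'_{vt}-1\otimes m'_t)\|\le\omega_m(|t|).
$$
Fix words $s,v,t$ with $|st|=n$. For $\xi\in K_{sv}$ and $\zeta\in K_{\bar vt}$, omitting the indices of $m$, $m'$ and $\gamma$, put
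$$
\delta(\xi,\zeta)=\gamma(m\xi,\zeta)-m\gamma(\xi,\zeta),\qquad\delta'(\xi,\zeta)=\gamma(\xi,m'\zeta)-m'\gamma(\xi,\zeta).
$$
The contraction $\mu$ satisfies $\mu((m_s\otimes1)\xi,\zeta)=(m_s\otimes1)\mu(\xi,\zeta)$. Replacing $m_{sv}$ by $m_s\otimes1$ before the contraction, and $m_s\otimes1$ by $m_{st}$ after it, we get the first of the inequalities
$$
\|\delta(\xi,\zeta)\|\le2\omega_m(|s|)\|\xi\|\,\|\zeta\|,\qquad\|\delta'(\xi,\zeta)\|\le2\omega_m(|t|)\|\xi\|\,\|\zeta\|.
$$
The second is proved in the same way.

Next, write $st=z_1z_2$ with $|z_1|,|z_2|\ge\lfloor n/2\rfloor$. Both $m_{st}m'_{st}$ and $m'_{st}m_{st}$ differ from $\pi_{st}(m_{z_1}\otimes m'_{z_2})\pi_{st}$ by at most $2\|m\|\,\omega_m(\lfloor n/2\rfloor)$ in norm. Hence
$$
\|[m_{st},m'_{st}]\|\le4\|m\|\,\omega_m(\lfloor n/2\rfloor).
$$

By \eqref{eq:product}, the contribution of the triple $(s,v,t)$ to $E(u_{sv}(\xi),u_{\bar vt}(\zeta))$ is $\theta_{s,v,t}^{-1}u_{st}(\eta)$, where
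\begin{align*}
\eta&=\gamma(m\xi,m'\zeta)-m\gamma(\xi,m'\zeta)-m'\gamma(m\xi,\zeta)+mm'\gamma(\xi,\zeta)\\
&=\delta'(m\xi,\zeta)-m\delta'(\xi,\zeta)\\
&=\delta(\xi,m'\zeta)-m'\delta(\xi,\zeta)+[m,m']\gamma(\xi,\zeta).
\end{align*}
We use the second line if $|t|\ge n/2$, and the third if $|s|\ge n/2$. In both cases
$$
\|\eta\|\le8\|m\|\,\omega_m(\lfloor n/2\rfloor)\|\xi\|\,\|\zeta\|.
$$
Now apply \eqref{eq:block}, and then \eqref{eq:tripod} for each of the $n+1$ possible values of $(|s|,|t|)$. This gives \eqref{eq:key} with $\kappa=1$.
\ep

\bp[Proof of Proposition~\ref{prop:decay}]
Consider the sesquilinear maps
$$
D_j(a,c)=(A_ja)^*c-a^*\bar A_jc,
$$
so that $B_j(a,b)=D_j(a,A_jb)$. We claim that
\begin{equation}\label{eq:L1}
\|\Delta_kD_j(a,c)\|_1\le C2^{k-j}\|a\|_2\|c\|_2.
\end{equation}
Take $w_0$ with $\|w_0\|_\infty\le1$ and put $w=\Delta_kw_0$. By Lemma~\ref{lem:single}, $\|w\|_\infty\le C$. Let $R_w$ be the operator of right multiplication by $w$ on $L^2$. Then
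$$
\tau\big((\Delta_kD_j(a,c))w_0\big)=\tau(D_j(a,c)w)=\tau\big(a^*[\bar A_j,R_w]c\big).
$$
The operators $e^{itL}$ are unitary on $L^2$. Since $w$ has spectrum in $[1,2^{k+1}]$, the function $t\mapsto e^{itL}R_we^{-itL}$ is an operator-valued trigonometric polynomial of degree at most $2^{k+1}$, and its norm is at most $\|w\|_\infty$. By Bernstein's inequality,
$$
\|[e^{itL},R_w]\|\le2^{k+1}|t|\,\|w\|_\infty.
$$
We have $\bar A_j=\int e^{iu2^{-j}L}d\rho(u)$ with $\int|u|\,d|\rho|(u)\le\|\phi f_j\|_\A\le C$. Hence $\|[\bar A_j,R_w]\|\le C2^{k-j}$, which proves~\eqref{eq:L1}.

By Lemma~\ref{lem:single} we also have $\|\Delta_kD_j(a,c)\|_\infty\le C\|a\|_\infty\|c\|_\infty$. Interpolating between this and \eqref{eq:L1}, we get
$$
\|\Delta_kD_j(a,c)\|_2\le C2^{(k-j)/2}\|a\|_4\|c\|_4.
$$

Now let $j=k+l$ with $l\ge3$. We have $A_ja=A_j\tD_ja$. Moreover, only the part of $a$ with spectrum in $[2^{j-2},2^{j+2}]$ contributes to $\Delta_k(a^*\Delta_jb)$. Therefore $\Delta_kB_j(a,b)=\Delta_kD_j(\tD_ja,A_jb)$. The ranges of $\Delta_k$ and $\Delta_{k'}$ are orthogonal for $|k-k'|\ge2$, so
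$$
\|Z_l(a,b)\|_2^2\le2\sum_k\|\Delta_kB_{k+l}(a,b)\|_2^2\le C2^{-l}\sum_j\|\tD_ja\|_4^2\|A_jb\|_4^2\le C2^{-l}[\tD_ja]_4^2\,[A_jb]_4^2.
$$
By Lemma~\ref{lem:single}, the last expression is at most $C2^{-l}\|a\|_4^2\|b\|_4^2$.
\ep

\begin{remark}
Hyperbolicity entered the proof of Theorem~\ref{thm:radial} only through \eqref{eq:Ozawa}. The theorem therefore holds for every finitely generated group whose word length satisfies that inequality.
\end{remark}

\bigskip

\begin{thebibliography}{GPX}

\bibitem[B1]{B1} T. Banica, \emph{Th\'eorie des repr\'esentations du groupe quantique compact libre $O(n)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{322} (1996), 241--244.

\bibitem[B2]{B2} T. Banica, \emph{Le groupe quantique compact libre $U(n)$}, Comm. Math. Phys. \textbf{190} (1997), 143--172.

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), 209--246.

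\bibitem[BF1]{BF1} M. Bo\.zejko and G. Fendler, \emph{Herz--Schur multipliers and completely bounded multipliers of the Fourier algebra of a locally compact group}, Boll. Un. Mat. Ital. A (6) \textbf{3} (1984), 297--302.

\bibitem[BF2]{BF2} M. Bo\.zejko and G. Fendler, \emph{A note on certain partial sum operators}, Banach Center Publ. \textbf{73} (2006), 117--125.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem[C]{C} M. Cotlar, \emph{A unified theory of Hilbert transforms and ergodic theorems}, Rev. Mat. Cuyana \textbf{1} (1955), 105--167.

\bibitem[DS]{DS} C. Dru\c{t}u and M. Sapir, \emph{Relatively hyperbolic groups with rapid decay property}, Int. Math. Res. Not. (2005), 1181--1194.

\bibitem[G]{G} V. Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. \textbf{22} (2012), 1361--1399.

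\bibitem[GPX]{GPX} A. Gonz\'alez-P\'erez, J. Parcet and R. Xia, \emph{Noncommutative Cotlar identities for groups acting on tree-like structures}, preprint, 2022.

\bibitem[Ha]{Ha} U. Haagerup, \emph{An example of a nonnuclear C$^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem[dlH]{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{307} (1988), 771--774.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{Estimates for translation invariant operators in $L^p$ spaces}, Acta Math. \textbf{104} (1960), 93--140.

\bibitem[J]{J} P. Jolissaint, \emph{Rapidly decreasing functions in reduced C$^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

\bibitem[JLX]{JLX} M. Junge, C. Le Merdy and Q. Xu, \emph{$H^\infty$ functional calculus and square functions on noncommutative $L^p$-spaces}, Ast\'erisque \textbf{305} (2006).

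\bibitem[JMP]{JMP} M. Junge, T. Mei and J. Parcet, \emph{Smooth Fourier multipliers on group von Neumann algebras}, Geom. Funct. Anal. \textbf{24} (2014), 1913--1980.

\bibitem[K]{K} A. Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra \textbf{31} (2003), 5361--5376.

\bibitem[LX]{LX} X.-Q. Lu and R. Xia, \emph{Hilbert transforms on graph products of finite von Neumann algebras}, preprint.

\bibitem[MN]{MN} S. Malacarne and S. Neshveyev, \emph{Martin boundaries of the duals of free unitary quantum groups}, arXiv:1805.09552.

\bibitem[MR]{MR} T. Mei and \'E. Ricard, \emph{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem[MRX]{MRX} T. Mei, \'E. Ricard and Q. Xu, \emph{A H\"ormander--Mikhlin multiplier theory for free groups and amalgamated free products of von Neumann algebras}, Adv. Math. \textbf{403} (2022), 108394.

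\bibitem[MS]{MS} T. Mei and M. de la Salle, \emph{Complete boundedness of heat semigroups on the von Neumann algebra of hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{369} (2017), 5601--5622.

\bibitem[O1]{O1} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. \textbf{2} (2008), 271--280.

\bibitem[O2]{O2} N. Ozawa, \emph{A comment on free group factors}, Banach Center Publ. \textbf{89} (2010), 241--245.

\bibitem[PX1]{PX1} G. Pisier and Q. Xu, \emph{Non-commutative martingale inequalities}, Comm. Math. Phys. \textbf{189} (1997), 667--698.

\bibitem[PX2]{PX2} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, in: Handbook of the geometry of Banach spaces, Vol.~2, North-Holland, Amsterdam, 2003, 1459--1517.

\bibitem[VVV]{VVV} S. Vaes and N. Vander Vennet, \emph{Poisson boundary of the discrete quantum group $\widehat{A_u(F)}$}, Compos. Math. \textbf{146} (2010), 1073--1095.

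\bibitem[VV]{VV} S. Vaes and R. Vergnioux, \emph{The boundary of universal discrete quantum groups, exactness, and factoriality}, Duke Math. J. \textbf{140} (2007), 35--84.

\bibitem[V]{V} R. Vergnioux, \emph{The property of rapid decay for discrete quantum groups}, J. Operator Theory \textbf{57} (2007), 303--324.

\end{thebibliography}

\end{document}
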